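\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defn}[prop]{Definition}
\newenvironment{ex}{\begin{trivlist}\item[]{\it Example:}}{\end{trivlist}}
\newenvironment{contex}{\begin{trivlist}\item[]{\it Example (cont'd):}}{\end{trivlist}}
\newenvironment{rem}{\begin{trivlist}\item[]{\it Remark.}}{\end{trivlist}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\II}{\mathrm{II}}
\newcommand{\lam}{\lambda}
\newcommand{\w}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\gt}{\tilde\gamma}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}

\begin{document}
\title[A three-manifold with no local $C^2$ immersion in $\R^5$]
{A Smooth Three-Manifold with No Local $C^2$ Isometric Immersion in $\R^5$}
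\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth Riemannian metric on $\R^3$ which admits no $C^2$
isometric immersion into $\R^5$ on any neighborhood of the origin. This
answers, in dimension three, Gromov's question about immersions of finite
smoothness below the Janet dimension. The obstruction comes from the spectral
parameter in the Gauss--Codazzi equations of hyperbolic space. We also obtain
principal coordinates for $C^2$ immersions of hyperbolic $n$-manifolds into
$\R^{2n-1}$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}
In this paper we will examine local {\it isometric immersions} of class $C^2$
of a smooth Riemannian $n$-manifold into $\R^N$. These are the $C^2$ solutions
$f$ of the system
\[ \langle \partial_i f,\partial_j f\rangle=g_{ij},\qquad 1\le i\le j\le n. \]
The number of equations, $s_n=n(n+1)/2$, is called the {\em Janet dimension}.
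By the theorem of Janet and Cartan, an analytic metric has local analytic
solutions when $N=s_n$. For $N<s_n$ the system is overdetermined, although
special metrics may still admit solutions.

\begin{ex} The hyperbolic metric $y_3^{-2}(dy_1^2+dy_2^2+dy_3^2)$ is induced,
on the region $y_3>\sqrt2$, by Schur's immersion
\[ f=\bigl(y_3^{-1}e^{iy_1},\ y_3^{-1}e^{iy_2},\ \varphi(y_3)\bigr)
\in\C^2\times\R=\R^5,\qquad (\varphi')^2=y_3^{-2}-2y_3^{-4}. \]
Hence hyperbolic $3$-space is locally immersed one dimension below $s_3=6$.
\end{ex}

A generic metric has no {\em smooth} local solutions when $N<s_n$ \cite{GR}.
One proves this by counting Taylor coefficients. For $n=3$ and $N=5$, the
$(k+1)$-jets of maps and the $k$-jets of metrics form spaces of dimensions
$5\binom{k+4}{3}$ and $6\binom{k+3}{3}$, and the first is smaller when
$k\ge15$. The count says nothing about maps with few derivatives, and indeed
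the Nash--Kuiper theorem provides local $C^1$ solutions in $\R^{n+1}$.

Gromov \cite[\S3]{G22} (see also \cite{G17}) asks for which $r\ge2$, if any,
all smooth Riemannian $n$-manifolds admit local or global $C^r$ isometric
immersions into $\R^{s_n-1}$. He points out that this may be possible when $r$
is small compared with $n$. For $n=2$ the Gauss equation rules it out. The
first nontrivial case is $n=3$, where the Gauss equation imposes no
restriction.

\begin{rem} In dimension three the curvature at a point is a symmetric matrix
$R$, and the Gauss equation in codimension two reads $R=\adj A_1+\adj A_2$. If
$R=\diag(r_1,r_2,r_3)$ with $r_1\neq0$, let $X=\diag(r_1/2,M,\pm M)$, with $M$
large and the sign chosen so that $\det X>0$. Then $\det(R-X)>0$ as well. Every
symmetric matrix $X$ with positive determinant is the adjugate of
$\sqrt{\det X}\,X^{-1}$, so the equation is always solvable.
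\end{rem}

We will show that for $n=3$ there is no such $r$, even locally. Let $g_0$ be
the hyperbolic metric on $\HH^n=\{y\in\R^n:y_n>0\}$, and let $o=(0,\dots,0,1)$.
We say that a $C^2$ immersion has {\em flat normal bundle} if its shape
operators commute at each point.

\begin{thm}\label{main} For each $n\ge3$ there is a complete smooth metric $g$
on $\HH^n$, equal to $g_0$ outside a compact set and agreeing with $g_0$ to
infinite order at $o$, such that no neighborhood of $o$ admits
\begin{itemize}
\item[(a)] a $C^2$ isometric immersion into $\R^{2n-1}$, or
\item[(b)] a $C^2$ isometric immersion with flat normal bundle into any $\R^N$.
\end{itemize}
The metric $g$ may be chosen arbitrarily $C^\infty$-close to $g_0$.
\end{thm}

Bryant, Griffiths and Yang \cite{BGY} proved that a smooth $3$-manifold has a
smooth isometric embedding into $\R^6$ near any point where its Einstein tensor
has rank at least two. Thus, for $n=3$ and every $2\le r\le\infty$, the least
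dimension in which the germ of $g$ at $o$ has a $C^r$ isometric immersion is
exactly $6$. For $n\ge4$ we have $2n-1<s_n-1$, and Theorem \ref{main} does not
decide Gromov's question.

The closest earlier results concern surfaces in $\R^3$. Pogorelov \cite{Pog}
and Nadirashvili and Yuan \cite{NY} found $C^{2,1}$ metrics with no local $C^2$
immersion. Smooth metrics were found recently, by OpenAI \cite{OAI} for smooth
immersions and by Luo and Wang \cite{LW} for $C^2$ immersions. Like these
authors, we let a sequence of small perturbations accumulate at a point. Their
obstructions, however, occur where the curvature vanishes, whereas the
curvature of our metric is as close to $-1$ as we please.

Our main tool is the one-parameter family of flat connections attached to an
immersion of a space form. For smooth immersions this family is well known
\cite{ABT,FP}; it is the linear system behind the B\"acklund transformation of
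Tenenblat and Terng \cite{TT}. We will show the following:
\begin{itemize}
\item The connections are still flat when the immersion is only $C^2$
(\S\ref{flatsec}).
\item For large values of the parameter, parallel transport along suitable
paths recovers the principal coordinates. As a result, the transport along such
a path determines the transport along its initial segments, up to a matrix
independent of the parameter (\S\ref{monosec}).
\item Consequently, a hyperbolic metric defined off a small ring cannot be
immersed if it has the wrong holonomy around the ring (\S\ref{ringsec}).
\end{itemize}
At no stage do we differentiate the second fundamental form. In
\S\ref{further} we use the same method to extend theorems of Moore,
Nikolayevsky and Bolotov to $C^2$ immersions.

\section{A family of flat connections}\label{flatsec}
In this section $g$ is a smooth metric on an open set $U\subset\R^n$, $n\ge2$,
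and $f:U\to\R^N$ is a $C^2$ isometric immersion. We set $p=N-n$ and $m=N+1$.

\subsection*{Structure equations}
Let $\theta$ be a smooth orthonormal coframe, written as a column, with dual
frame $E_1,\dots,E_n$. After shrinking $U$, we complete the vectors $df(E_i)$
by a $C^1$ normal frame to obtain a $C^1$ map $P:U\to O(N)$. Write
\[ P^{-1}dP=\begin{pmatrix}\w&-\alpha^T\\ \alpha&\varpi\end{pmatrix}. \]
The entries are continuous $1$-forms, and $\alpha$ represents the second
fundamental form $\II$. Differentiating $df=P\binom{\theta}{0}$ gives
\begin{equation}\label{first}
d\theta+\w\wedge\theta=0,\qquad \alpha\wedge\theta=0,
\end{equation}
so $\w$ is the Levi-Civita form of $g$. By mollifying $P$ one sees that
$d(P^TdP)=dP^T\wedge dP$ in the sense of distributions. This gives the Gauss,
Codazzi and Ricci equations in the same sense:
\begin{equation}\label{GCR}
\begin{gathered}
d\w+\w\wedge\w=\alpha^T\wedge\alpha,\qquad
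d\alpha+\alpha\wedge\w+\varpi\wedge\alpha=0,\\
d\varpi+\varpi\wedge\varpi=\alpha\wedge\alpha^T.
\end{gathered}
\end{equation}
Both sides of the Gauss equation are continuous, so it holds pointwise.

Let $Z\subset U$ be the set of points at which all sectional curvatures equal
$-1$ and the shape operators commute. On $Z$ we have
\begin{equation}\label{onZ}
\alpha^T\wedge\alpha=-\theta\wedge\theta^T,\qquad \alpha\wedge\alpha^T=0.
\end{equation}
We will use the following algebraic result \cite{Car}, in the form given in
\cite{Moore}.

\begin{thm*}[Cartan] Let $\Phi_1,\dots,\Phi_n$ be symmetric bilinear forms on
an $n$-dimensional real vector space, with trivial common kernel, such that
\[ \textstyle\sum_a\bigl(\Phi_a(X,Y)\Phi_a(X',Y')-\Phi_a(X,Y')\Phi_a(X',Y)\bigr)=0 \]
for all $X,Y,X',Y'$. Then there is a basis in which all the $\Phi_a$ are
diagonal.
\end{thm*}

Suppose that $N=2n-1$. At a point where all sectional curvatures are $-1$, the
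Gauss equation says that $g$ and the $n-1$ components of $\II$ satisfy these
hypotheses. So in this case {\em every such point lies in $Z$}.

\subsection*{Principal forms}
At a point of $Z$ there is an orthonormal basis $e_1,\dots,e_n$ with
$\II(e_i,e_k)=\delta_{ik}\eta_i$, and the Gauss equation gives
$\langle\eta_i,\eta_k\rangle=-1$ for $i\ne k$. Hence the $\eta_i$ are nonzero
and distinct, and the vectors $V_i=(\eta_i,1)\in\R^{p+1}$ are mutually
orthogonal. In particular, $m\ge2n$. We define the {\em principal forms}
\[ \xi_i=|V_i|\,g(e_i,\cdot\,),\qquad i=1,\dots,n. \]
Since the $\eta_i$ are distinct, the $e_i$ and $\xi_i$ are unique up to order
and signs. A limit of bases diagonalizing $\II$ again diagonalizes $\II$.
Therefore, any labeling at one point of $Z$ extends continuously to the nearby
points of $Z$. We always use such a labeling.

\begin{contex} For Schur's immersion, the principal forms are $dy_1$, $dy_2$
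and $dy_3/\sqrt{y_3^2-2}$.
\end{contex}

\subsection*{The spectral parameter}
For $\lam\in\C^*$, let $s=\frac12(\lam-\lam^{-1})$ and
$t=\frac12(\lam+\lam^{-1})$, so that $t^2=1+s^2$. Define $m\times m$ matrices
of $1$-forms, with blocks corresponding to $\R^m=\R^n\oplus\R^p\oplus\R$, by
\[ \Omega_\lam=\begin{pmatrix}\w&s\alpha^T&t\theta\\ s\alpha&\varpi&0\\
t\theta^T&0&0\end{pmatrix},\qquad
J=\begin{pmatrix}0&\alpha^T&\theta\\ \alpha&0&0\\ \theta^T&0&0\end{pmatrix}. \]
Then $\Omega_\lam=\frac\lam2J+O(1)$ as $\lam\to\infty$. At a point of $Z$, the
lower left $(p+1)\times n$ block of the symmetric matrix $J(X)$ takes $e_i$ to
$\xi_i(X)V_i/|V_i|$. Hence the eigenvalues of $J(X)$ are $\pm\xi_i(X)$,
together with $m-2n$ zeros. The eigenvectors for the former are
$(e_i,\pm V_i/|V_i|)$, which do not depend on $X$.

For a piecewise $C^1$ path $\gamma$, the {\em transfer matrix} $T_\gamma(\lam)$
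is the final value of the solution of $T'=T\,\Omega_\lam(\gamma')$ with initial
value $I$. It has determinant one and is real for real $\lam$, and
$T_{\gamma_1\gamma_2}=T_{\gamma_1}T_{\gamma_2}$. We will also need the
following properties.
\begin{itemize}
\item[(T1)] $T_\gamma^{\pm1}$ is holomorphic on $\C^*$, with norm at most
$e^{C(|\lam|+1/|\lam|)}$.
\item[(T2)] $T_\gamma(\lam)$ is unitary for imaginary $\lam$, since
$\Omega_\lam$ is then skew-Hermitian.
\item[(T3)] $T_\gamma(1/\lam)$ and $T_\gamma(-\lam)$ are the conjugates of
$T_\gamma(\lam)$ by $\diag(I,-I,1)$ and $\diag(I,-I,-1)$, respectively.
\end{itemize}

\begin{prop}\label{flat} Let $U'\subset Z$ be an open subset of $U$. Paths in
$U'$ which are homotopic in $U'$ with fixed endpoints have the same transfer
matrices.
\end{prop}
\begin{proof} We first check that
$d\Omega_\lam+\Omega_\lam\wedge\Omega_\lam=0$ on $U'$ as distributions. By
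\eqref{GCR} and \eqref{onZ}, the diagonal blocks are
\[ (t^2-1-s^2)\,\theta\wedge\theta^T,\qquad (1+s^2)\,\alpha\wedge\alpha^T,
\qquad t^2\,\theta^T\wedge\theta, \]
and these vanish. Up to sign and transposition, the other blocks are
\[ s(d\alpha+\alpha\wedge\w+\varpi\wedge\alpha),\qquad
t(d\theta+\w\wedge\theta),\qquad st\,\alpha\wedge\theta, \]
which vanish by \eqref{first} and \eqref{GCR}.

Now fix $\lam$, and let $\Omega^\eps$ be a mollification of
$\Omega=\Omega_\lam$. Its curvature is
$\Omega^\eps\wedge\Omega^\eps-(\Omega\wedge\Omega)^\eps$. This tends to zero
uniformly on compact subsets of $U'$, because $\Omega$ is continuous. Fix a
piecewise $C^1$ homotopy between the two paths. Their transfer matrices for
$\Omega^\eps$ differ by at most a constant times the supremum of the curvature
along the homotopy, and we let $\eps\to0$.
\end{proof}

The last step is the classical integrability theorem for continuous
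coefficients \cite{HW50}.

\section{Monotone paths}\label{monosec}
\begin{defn} A tangent vector $X$ at a point of $Z$ is {\em monotone} if
\[ \xi_1(X)>\xi_2(X)>\dots>\xi_n(X)>0. \]
A piecewise $C^1$ path $\gamma$ in $Z$ is {\em monotone} if all its one-sided
velocity vectors are. For such a path we set
\begin{gather*}
x_i(\gamma)=\int_\gamma\xi_i,\qquad
x(\gamma)=(x_1(\gamma),\dots,x_n(\gamma)),\\
\mu(\gamma)=(x_1(\gamma),\dots,x_n(\gamma),0,\dots,0,
-x_n(\gamma),\dots,-x_1(\gamma))\in\R^m.
\end{gather*}
\end{defn}

\subsection*{Growth of transfer matrices}
The next result shows that $x(\gamma)$ can be read off from $T_\gamma$.

\begin{prop}\label{growth} If $\gamma$ is monotone, then the singular values
$\sigma_1\ge\dots\ge\sigma_m$ of $T_\gamma(\lam)$ satisfy
\[ \log\sigma_k=\tfrac\lam2\,\mu_k(\gamma)+o(\lam)\qquad\text{as }\lam\to+\infty. \]
\end{prop}
\begin{proof} Since $\|\Lambda^kT_\gamma\|=\sigma_1\cdots\sigma_k$, we must
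show that
\begin{equation}\label{wedge}
\log\|\Lambda^kT_\gamma\|=\tfrac\lam2(\mu_1+\dots+\mu_k)+o(\lam).
\end{equation}
For $k=m$ this is trivial, so let $k<m$. The rows of $\Lambda^kT$ satisfy
\[ u'=u\bigl(\tfrac\lam2\,Q\Delta Q^T+B_\lam\bigr). \]
Here $B_\lam$ is bounded uniformly for $\lam\ge1$, the matrix $Q$ is orthogonal
and continuous along the path, and $\Delta$ is diagonal and piecewise
continuous. The first entry $d$ of $\Delta$ is the largest, and it is the sum
of the $k$ largest eigenvalues of $J(\gamma')$. Thus
$\int d=\mu_1+\dots+\mu_k$. The estimate $|u|'\le(\frac\lam2d+C)|u|$ gives the
upper bound in \eqref{wedge}.

For the lower bound, suppose first that $k\le n$ or $k\ge m-n$. By
monotonicity, $d$ exceeds the other entries of $\Delta$ by at least some
constant $\kappa>0$. Let $0<\eps<\kappa/4$, and choose a $C^1$ path
$\tilde Q$ of orthogonal matrices uniformly close to $Q$. If it is close
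enough, then for all large $\lam$,
\[ (u\tilde Q)'=\tfrac\lam2\,(u\tilde Q)(\Delta+E),\qquad \|E\|\le\eps. \]
Write $u\tilde Q=(a,b)$ with $a$ scalar, and take the solution starting at
$(1,0)$. As long as $|b|\le a$,
\[ a'\ge\tfrac\lam2(d-2\eps)a,\qquad
|b|'\le\tfrac\lam2\bigl((d-\kappa)|b|+2\eps a\bigr). \]
When $|b|=a$, these give $a'-|b|'\ge\frac\lam2(\kappa-4\eps)a>0$. Hence
$|b|\le a$ along the whole path, and the final value of $a$ is at least
$\exp\bigl(\frac\lam2\int(d-2\eps)\bigr)$. Since $\eps$ is arbitrary,
\eqref{wedge} follows.

Finally, $\log(\sigma_1\cdots\sigma_k)$ is a concave function of $k$, while
$\mu_1+\dots+\mu_k$ is constant for $n\le k\le m-n$. So the lower bounds for
$k=n$ and $k=m-n$ imply those for the intermediate values.
\end{proof}

\subsection*{Factorizations}
We now compare two ways of factoring the same transfer matrix.

\begin{prop}\label{factor} Let $\gamma=\gamma_1\gamma_2$ and $\gt=\gt_1\gt_2$
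be monotone paths such that $T_\gamma=T_{\gt}$ on $\C^*$ and
$x(\gamma_1)=x(\gt_1)$. Then the matrix
\[ W=T_{\gamma_1}(\lam)^{-1}\,T_{\gt_1}(\lam) \]
does not depend on $\lam$.
\end{prop}

The proof requires a lemma from linear algebra. It is an elementary relative of
the higher rank Morse lemma \cite{KLP}. The use of the Phragm\'en--Lindel\"of
principle which follows it is familiar from the factorization theory of entire
matrix functions \cite{Pot,dB}.

\begin{lem}\label{linalg} Let $A\in GL(m,\R)$ and $M\ge1$. Suppose that for
each $k$, the wedge product of the first $k$ rows of $A$ and the wedge product
of the first $k$ columns of $A^{-1}$ have norm at most $M$. Then
$\|A^{-1}\|\le mM^2$ and $\|A\|\le M(mM^2)^{m-1}$.
\end{lem}
\begin{proof} Multiplying $A$ on the right by an orthogonal matrix changes
neither the hypotheses nor the conclusion. So we may assume that $A$ is lower
triangular with positive diagonal. Let $\pi_k$ be the product of its first $k$
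diagonal entries, with $\pi_0=1$. The hypothesis on rows says that
$\pi_k\le M$. For $i\ge k$, the minor of $A^{-1}$ with rows $1,\dots,k-1,i$ and
columns $1,\dots,k$ equals $(A^{-1})_{ik}/\pi_{k-1}$. Hence
$|(A^{-1})_{ik}|\le M^2$, which gives the first bound. The second follows from
$\|A\|\le|\det A|\,\|A^{-1}\|^{m-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{factor}] By Proposition \ref{growth},
$\mu(\gamma)=\mu(\gt)$. Since $\mu$ is additive, $\mu(\gamma_i)=\mu(\gt_i)$ for
$i=1,2$. For $\lam>0$, write $T_\gamma=QDQ'$, where $Q,Q'$ are orthogonal and
$D=\diag(\sigma_1,\dots,\sigma_m)$. Set
\[ D_1=\exp\bigl(\tfrac\lam2\diag\mu(\gamma_1)\bigr),\qquad D_2=D_1^{-1}D. \]
The $k$th diagonal entry of $D_2$ is
$\exp(\frac\lam2\mu_k(\gamma_2)+o(\lam))$. Consider
\[ A=D_1^{-1}Q^{-1}T_{\gamma_1},\qquad\text{for which}\qquad
A^{-1}=T_{\gamma_2}Q'^{-1}D_2^{-1}. \]
The wedge product of the first $k$ rows of $A$ has norm at most
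$\|\Lambda^kT_{\gamma_1}\|$ divided by the product of the first $k$ entries of
$D_1$. By \eqref{wedge}, this ratio is $e^{o(\lam)}$. The same bound holds for
the first $k$ columns of $A^{-1}$, using $\gamma_2$ and $D_2$. Lemma
\ref{linalg} now gives $\|A^{\pm1}\|\le e^{o(\lam)}$.

The same argument applies to $\tilde A=D_1^{-1}Q^{-1}T_{\gt_1}$, with the same
matrices $Q,Q',D_1,D_2$. Since $W=A^{-1}\tilde A$, we obtain
\begin{equation}\label{subexp}
\|W(\lam)\|\le e^{o(\lam)}\qquad\text{as }\lam\to+\infty.
\end{equation}

Let $H=\{\operatorname{Re}\lam\ge0,\ |\lam|\ge1\}$, and let $\eps>0$. By (T1),
the function $e^{-\eps\lam}W(\lam)$ has at most exponential growth on $H$. It
is bounded on the real axis by \eqref{subexp}, and on the imaginary axis by
(T2). The Phragm\'en--Lindel\"of principle, applied in each of the two
quadrants, shows that it is bounded on $H$. Its norm is therefore at most its
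supremum on $\partial H$, which is bounded independently of $\eps$. Letting
$\eps\to0$, we see that $W$ is bounded on $H$. By (T3), $W$ is bounded on
$\C^*$, and Liouville's theorem shows that it is constant.
\end{proof}

\section{A hyperbolic metric with dislocations}\label{ringsec}
In this section we prove Theorem \ref{main}, so $n\ge3$. Lengths, balls and dot
products refer to the Euclidean structure of the coordinates $y$.

\subsection*{The metric}
Choose $n^2+1$ pairwise non-parallel unit vectors in $\R^n$, and let
$w_1,w_2,\dots$ run through them periodically. For $j\ge1$, set
\[ c_j=o+(2^{-j},0,\dots,0),\qquad r_j=2^{-j}/100,\qquad \eps_j=1/j. \]
The open balls $B_j$ with center $c_j$ and radius $10r_j$ are disjoint, miss
$o$, and converge to $o$. On $B_j$ we use the functions
\[ Y=(y-c_j)/r_j,\qquad h=Y\cdot w_j,\qquad \rho=|Y-hw_j|. \]
The ball $B_j$ contains the solid cylinder $\Pi_j$ and the ring $S_j$ given by
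\[ \Pi_j=\{\rho\le\tfrac32,\ |h|\le\eps_j\},\qquad
S_j=\{1\le\rho\le\tfrac32,\ |h|\le\eps_j\}. \]

Let $\chi,\psi$ be smooth functions on $\R$, with $\chi=1$ on $(-\infty,1]$,
$\chi=0$ on $[\frac32,\infty)$, $\psi=0$ on $(-\infty,-1]$ and $\psi=1$ on
$[1,\infty)$. The $1$-form
\[ \nu_j=\chi(\rho)\,d\bigl(\psi(h/\eps_j)\bigr) \]
is smooth, supported in $\Pi_j$, and closed outside $S_j$. Given $k\ge0$ and
$0<\eps\le\frac12$, choose $b_j>0$ with
$\|b_j\nu_j\|_{C^{j+k}}\le2^{-j}\eps$. Then $\nu=\sum b_j\nu_j$ is smooth and
compactly supported, vanishes to infinite order at $o$, and has $C^k$ norm at
most $\eps$. We let $g$ be the metric with orthonormal coframe
\begin{equation}\label{metric}
\theta=y_n^{-1}\,(dy_1+\nu,\ dy_2,\ \dots,\ dy_n)^T.
\end{equation}
It is complete and has the asserted relation to $g_0$. In particular, its
sectional curvatures at $o$ are all $-1$.

On $U_j=B_j\setminus S_j$ we may locally write $\nu=d\phi$. The map
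\begin{equation}\label{chart}
y\mapsto(y_1+\phi(y),\ y_2,\ \dots,\ y_n)
\end{equation}
pulls the coframe $\theta_0=y_n^{-1}(dy_1,\dots,dy_n)^T$ back to $\theta$.
Hence $g$ has curvature $-1$ on $U_j$. Its holonomy around $S_j$ is a
horizontal translation by $\pm b_j$.

Now suppose that $f$ is an immersion of a neighborhood of $o$ as in (a) or (b).
We apply \S\ref{flatsec} with the coframe \eqref{metric}. In both cases $Z$
contains $o$, and it contains $U_j$ for all large $j$.

The {\em Gauss map}, which assigns to $y$ the normal space $P(y)\R^p$, is of
class $C^1$. Its differential at $o$ is injective, because
$\II(X,e_i)=g(X,e_i)\eta_i$ and $\eta_i\ne0$. We shrink the neighborhood so
that the Gauss map is injective.

\subsection*{Two paths}
The equations $\xi_i=0$ and $\xi_i=\pm\xi_k$ ($i<k$) define $n^2$ hyperplanes
in the tangent space at $o$. So one of our $n^2+1$ vectors, say $w$, is normal
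to none of them. Then $w^\perp$ contains a unit vector $v$ lying in none of
them. After reordering the $\xi_i$ and changing their signs, $v$ is monotone at
$o$. By continuity, there is $\delta\in(0,1)$ such that all vectors within
distance $\delta$ of $v$ are monotone at all points of $Z$ near $o$. From now
on, $j$ is a large index with $w_j=w$ and $\eps_j<\delta/4$.

For a point $u$, let $\gamma^\pm_u$ be the polygonal path whose vertices, in
the coordinates $Y$, are
\[ -4v,\qquad -2v\pm\delta w,\qquad u,\qquad 2v\pm\delta w,\qquad 4v. \]
We allow $u$ to range over the convex set
\[ K^\pm=\{|u|\le\delta,\ \rho(u)\le\delta/10,\ \pm h(u)\ge-\delta/10\}, \]
which contains the point $\pm\delta w$ and the ball
$K=\{|u|\le\delta/10\}$.

\begin{lem}\label{paths} For $u\in K$, the paths $\gamma^+_0$ and $\gamma^-_u$
lie in $U_j$, are monotone, and are homotopic in $U_j$ with fixed endpoints.
\end{lem}
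\begin{proof} Let $u\in K^\pm$. The path $\gamma_u^\pm$ lies in $|Y|\le4$, and
$\rho\ge2$ on its first and last segments. A point on one of the two middle
segments is a convex combination of $u$ and a neighboring vertex. Let $\tau$ be
the weight of that vertex. Then $\rho\le2\tau+\delta/10$ and
$\pm h\ge\tau\delta-\delta/10$. If $\rho\ge1$, then $\tau\ge2/5$. Therefore,
\begin{equation}\label{miss}
\rho\ge1\ \Longrightarrow\ \pm h\ge3\delta/10>\eps_j
\qquad\text{on the middle segments.}
\end{equation}
So $\gamma_u^\pm$ misses $S_j$.

Moving $u$ within $K^\pm$, we see that $\gamma^\pm_u$ is homotopic in $U_j$ to
$\gamma^\pm_{\pm\delta w}$. These last two paths miss all of $\Pi_j$. Since
$\Pi_j$ is a compact convex neighborhood of the center, $B_j\setminus\Pi_j$ has
the homotopy type of $S^{n-1}$. It is simply connected because $n\ge3$, so the
two paths are homotopic.

Finally, for $u\in K$, each edge vector of $\gamma_u^\pm$ is twice a vector
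within distance $\delta/2+\delta/20$ of $v$. Hence the paths are monotone.
\end{proof}

Split the paths at their middle vertices, writing
$\gamma_0^+=\gamma_1\gamma_2$ and $\gamma^-_u=\gt_1^u\gt_2^u$.

\begin{lem}\label{match} If $j$ is large, there is $u\in K$ with
$x(\gt_1^u)=x(\gamma_1)$.
\end{lem}
\begin{proof} Let $\Xi:\R^n\to\R^n$ be the isomorphism $(\xi_1,\dots,\xi_n)$ at
$o$. The map
\[ F(u)=u-(r_j\Xi)^{-1}\bigl(x(\gt_1^u)-x(\gamma_1)\bigr) \]
is continuous on $K$. It would vanish identically if the $\xi_i$ were replaced
by their values at $o$. The $\xi_i$ are continuous on $Z$, and our paths have
length at most $5r_j$. Hence $\sup_K|F|\to0$ as $j\to\infty$. For large $j$,
$F$ maps $K$ into itself, and Brouwer's theorem gives a fixed point.
\end{proof}

\subsection*{Holonomy}
We can now complete the argument.

\begin{proof}[Proof of Theorem \ref{main}] Fix $j$ and $u$ as in Lemma
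\ref{match}, and write $\gt_1=\gt_1^u$. Let $z$ and $\tilde z$ be the final
points of $\gamma_1$ and $\gt_1$. By Lemma \ref{paths} and Proposition
\ref{flat}, the paths $\gamma_0^+$ and $\gamma_u^-$ have the same transfer
matrices. By Proposition \ref{factor}, $W=T_{\gamma_1}^{-1}T_{\gt_1}$ is
independent of $\lam$. We evaluate it at two values of the parameter.

At $\lam=i$ we have $s=i$ and $t=0$. Thus
$\Omega_i=C(P^{-1}dP)C^{-1}\oplus0$, where $C=\diag(I_n,iI_p)$. It follows that
\begin{equation}\label{Wi}
W=C\,P(z)^{-1}P(\tilde z)\,C^{-1}\oplus1.
\end{equation}
At $\lam=1$ we have $s=0$, so all transfer matrices preserve the summand
$\R^p$. Hence $W$ preserves it, and \eqref{Wi} shows that
$P(\tilde z)\R^p=P(z)\R^p$. Since the Gauss map is injective, $\tilde z=z$.
Thus $u=0$, and $W=I$ by \eqref{Wi}. In particular,
\begin{equation}\label{equal}
T_{\gamma_1}(1)=T_{\gt_1}(1).
\end{equation}

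We now compute these two matrices from the metric. In the hyperboloid model of
$g_0$, let $\Psi(y)$ be the matrix whose columns are the frame dual to
$\theta_0$, followed by the point $y$ itself. If $\w_0$ is the Levi-Civita form
of $\theta_0$, then
\[ \Psi^{-1}d\Psi=\begin{pmatrix}\w_0&\theta_0\\ \theta_0^T&0\end{pmatrix}. \]
The maps \eqref{chart} pull this back to the block of $\Omega_1$ acting on
$\R^n\oplus\R$. Continuing one of these maps along a path $\gamma$ in $U_j$
from $y$ to $y'$, we find that the corresponding block of $T_\gamma(1)$ is
\[ \Psi(y)^{-1}\,\Psi\Bigl(y_1'+\int_\gamma\nu,\ y_2',\ \dots,\ y_n'\Bigr). \]
The last column of $\Psi$ determines its argument. So \eqref{equal} implies
that $\int_{\gamma_1}\nu=\int_{\gt_1}\nu$.

On the other hand, $\nu$ vanishes on the first segments of $\gamma_1$ and
$\gt_1$. By \eqref{miss}, it equals $b_j\,d(\psi(h/\eps_j))$ on their second
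segments, which run from $h=\delta$ and $h=-\delta$, respectively, to $h=0$.
Therefore
\[ \int_{\gamma_1}\nu=b_j(\psi(0)-1),\qquad \int_{\gt_1}\nu=b_j\psi(0). \]
Since $b_j>0$, this is a contradiction.
\end{proof}

\begin{rem} The hypothesis $n\ge3$ enters in Lemma \ref{paths}. For $n=2$ the
two paths pass on opposite sides of $\Pi_j$ and cannot be deformed into each
other. Indeed, a negatively curved surface is always locally immersible in
$\R^3$.
\end{rem}

\section{Further Results}\label{further}
\subsubsection*{Principal coordinates}
For a smooth immersion of a hyperbolic manifold, the principal forms are closed
\cite{Moore}. The usual proof differentiates the principal directions, so it
needs at least three derivatives. For surfaces in $\R^3$, Hartman and Wintner
\cite{HW51} showed that two derivatives suffice for this theory. Proposition
\ref{growth} gives the same conclusion in all dimensions.

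\begin{thm}\label{coords} Let $M^n$, $n\ge2$, have constant curvature $-1$. Let
$f:M\to\R^N$ be a $C^2$ isometric immersion, and suppose that $N=2n-1$ or that
$f$ has flat normal bundle. Then near each point there are $C^1$ coordinates
$x_1,\dots,x_n$ with $dx_i=\xi_i$. In these coordinates
\[ g=\sum a_i^2\,dx_i^2,\qquad \II=\sum a_i^2\eta_i\,dx_i^2,\qquad
a_i=(1+|\eta_i|^2)^{-1/2}. \]
\end{thm}
\begin{proof} Here every point lies in $Z$. Monotone vectors form a nonempty
open cone, so on a small ball we can choose smooth coordinates whose coordinate
vectors are all monotone. The boundary of a coordinate rectangle then consists
of two monotone paths with the same endpoints. By Propositions \ref{flat} and
\ref{growth}, each $\xi_i$ has the same integral along both. A continuous
$1$-form whose integral around every coordinate rectangle vanishes is locally
the differential of a $C^1$ function. The formulas for $g$ and $\II$ follow
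from the definition of $\xi_i$.
\end{proof}

\subsubsection*{Complete manifolds}
With these coordinates available, the arguments of Nikolayevsky \cite{Nik} and
Bolotov \cite{Bol} for smooth immersions apply without change. We recall them
briefly.

\begin{cor} In Theorem \ref{coords}, suppose that $M$ is connected and
complete. Then $M$ is simply connected and $\II$ is unbounded.
\end{cor}
\begin{proof} On the universal cover $\HH^n$ the $\xi_i$ may be labeled
globally, and they integrate to a $C^1$ map $x:\HH^n\to\R^n$. Since $a_i\le1$,
this local diffeomorphism does not shorten any curve. By completeness it is a
covering, hence a diffeomorphism, and $x^{-1}$ is $1$-Lipschitz.

A deck transformation permutes the forms $\pm\xi_i$, so some positive power of
it acts as a translation in the coordinates $x$. This power is an isometry of
$\HH^n$ with bounded displacement, so it is the identity. The deck group is
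torsion-free, and is therefore trivial. Finally, if $\II$ were bounded then $x$
would be bi-Lipschitz, contradicting the exponential volume growth of $\HH^n$.
\end{proof}

\section*{Concluding Remarks}
Our method leaves several questions open:
\begin{itemize}
\item Does a generic smooth metric in dimension three, or some analytic one,
fail to have local $C^2$ immersions in $\R^5$? Our proof needs the curvature to
be exactly constant away from the rings.
\item Does Theorem \ref{main} hold for $C^{1,1}$ immersions? The principal
directions may then have branch points (see \cite{DKM} for surfaces), and the
proofs of Proposition \ref{growth} and Lemma \ref{match} no longer apply.
\item Does every smooth Riemannian $4$-manifold have local $C^2$ isometric
immersions in $\R^9$? This is the next case of Gromov's question. In that
codimension the Gauss equation does not force the normal bundle to be flat, and
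we have no substitute for the family $\Omega_\lam$.
\end{itemize}

\end{document}
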